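# Width and dimension of passive scalar cliffs in the Kraichnan flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that one exponent governs the high-order structure functions of a passive scalar, the frequency of its cliffs, and their arrangement in space. The flow is the incompressible Kraichnan model in dimension $d\ge2$, with roughness $1<\xi<2$, a viscous cutoff $\eta$ and any fixed Prandtl number. The structure function exponents saturate at a finite value $\zeta_\infty$. A jump of fixed amplitude across the Kolmogorov scale $\eta$ has probability $\eta^{\zeta_\infty+o(1)}$, while jumps thinner by a power of $\eta$ are rarer than any power. The mean box-counting dimension of these cliffs is $d-\zeta_\infty$ if this number is nonnegative. Otherwise they disappear from bounded regions as $\eta\to0$.

---

A scalar stirred by turbulence forms well mixed plateaux bounded by sharp fronts, the cliffs. In low temperature helium, Moisy, Willaime, Andersen and Tabeling [1] found that the structure function exponents level off near 1.45, and that the cliffs are about 13 Kolmogorov lengths wide for $100\le R_\lambda\le650$. They left open how the spatial distribution of the cliffs relates to the saturation. Saturation had been predicted for the Kraichnan model [2] by closure and instanton arguments [3]. Celani *et al.* [4] observed it numerically, distinguished fronts of dissipative width from wider ones, and connected it with their geometry. In Navier–Stokes simulations, Iyer *et al.* [5] measured $\zeta_\infty\simeq1.2$ and a box dimension $D_F\simeq1.8$ for the gradients of order $\theta_{\rm rms}/\eta$, in agreement with

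$$\zeta_\infty+D_F=d. \tag{1}$$

These findings, like the recent description in Ref. [6], rest on data or on phenomenology. The rigorous literature treats the zero-diffusivity limit and second-order statistics [7,8], rough data near the initial time [9], and finite orders in steady flows of small Hurst exponent [10]. Saturation alone does not give (1). Moments do not distinguish fixed amplitudes from slowly vanishing ones, and they say nothing about clustering. In this Letter we obtain the probability, the width and the box count of the cliffs in the Kraichnan model at positive diffusivity. Saturation is proved along the way. The strategy, a non-intersection exponent followed by a second moment estimate, is inspired by Lawler's work on Brownian cut points [11].

The flow is defined as follows. Fix $d\ge2$ and $1<\xi<2$, and put $z=2-\xi$. The velocity is a sum of independent centered Gaussian layers, white in time. The layers of size between $\ell$ and $\ell+d\ell$ have spatial covariance $\ell^{\xi-1}R((x-y)/\ell)\,d\ell$, where

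$$R_{ij}(x)=e^{-|x|^2}\Big[\delta_{ij}+\frac{2}{d-1}\big(x_ix_j-|x|^2\delta_{ij}\big)\Big].$$

This covariance is isotropic and incompressible, with spectrum proportional to $(|k|^2\delta_{ij}-k_ik_j)e^{-|k|^2/4}$. The field $u^\eta$ contains the layers $\ell\ge\eta$, with $\eta\le1$. From each layer $\ell>1$ we subtract its value at the origin, which removes a divergent uniform sweeping. The diffusivity is $\kappa=\kappa_0\eta^\xi$, so the fixed constant $\kappa_0>0$ plays the role of an inverse Prandtl number. The case $\xi=4/3$ gives Kolmogorov's law $\eta\propto\kappa^{3/4}$.

Particles obey

$$dX=u^\eta(dt,X)+\sqrt{2\kappa}\,dB,$$

which generates a smooth volume-preserving flow [12]. Different particles have independent Brownian motions $B$. Let $K_{s,t}(x)=K^\eta_{s,t}(x)$ be the law at time $t$, given the velocity, of a particle released from $x$ at time $s$. By time reversal, the advected and diffused scalar at time 1 has the law of

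$$\theta(x)=\int\theta_0\,dK_{0,1}(x).$$

The initial field $\theta_0$ is independent of the flow, centered, Gaussian, homogeneous and isotropic. Its spectrum is any strictly positive Schwartz function.

We write $\delta_r\theta=\theta(x+re_1)-\theta(x)$ and $S_p(r)=\langle|\delta_r\theta|^p\rangle$. Brackets average over everything, and $\mathsf E$ averages over particles at fixed velocity. Given $a>0$, a site $x\in\eta\mathbb Z^d$ is a *cliff* if $|\theta(x+\eta e_1)-\theta(x)|>a$. This is a finite-difference form of the criterion in Ref. [5].

**Theorem.** *There is a number $\zeta=\zeta_\infty\in(0,\infty)$, depending only on $d$ and $\xi$, such that the following holds for every $a>0$.*

*(a) As $r\to0$, uniformly in $0<\eta\le r$,*

$$P(|\delta_r\theta|>a)=r^{\zeta+o(1)}. \tag{2}$$

*For every $\delta>0$ and every sufficiently large $p$, we have $r^{\zeta+\delta}\le S_p(r)\le r^{\zeta-\delta}$ for all small $r$ and all $\eta\le r$.*

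*(b) For every $\delta>0$ and every sufficiently large $p$, we have $\eta^{\zeta+\delta}\le\langle|\eta\nabla\theta|^p\rangle\le\eta^{\zeta-\delta}$ for small $\eta$. For every $\epsilon>0$, the probability that $\theta$ changes by more than $a$ over a distance $\eta^{1+\epsilon}$, anywhere in the unit cube, is smaller than every power of $\eta$.*

*(c) Let $Q$ be an $m$-dimensional coordinate cube of side $r$ with a corner at a site, where $1\le m\le d$. As $\eta\to0$, uniformly in $\eta\le r\le1$,*

$$P(Q\text{ contains a cliff})=\eta^{o(1)}\min\{r^\zeta,\ (r/\eta)^m\eta^\zeta\}. \tag{3}$$

Taking $m=d$, the mean number of boxes of side $r$ needed to cover the cliffs in the unit cube is $\eta^{o(1)}r^{-(d-\zeta)}$ if $\zeta\le d$. This is relation (1). If $\zeta>d$, the mean number is $\eta^{\zeta-d+o(1)}$ and tends to zero.

Throughout the proof, $c$ and $C$ denote positive constants independent of $\eta$ and $r$. The relative positions of finitely many particles form a diffusion that is unaffected by the subtraction at the origin. Its law is invariant under translations, rotations and the scaling $(x,t,\eta)\mapsto(\lambda x,\lambda^zt,\lambda\eta)$. A kernel can be recovered from infinitely many sample particles. Hence these symmetries hold for every functional of the kernels that is unchanged by a common translation, and we apply them only to such functionals.

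With $\|\cdot\|$ the total variation norm, our main observable is

$$A_{s,t}(x,y)=\tfrac12\|K_{s,t}(x)-K_{s,t}(y)\|\in[0,1].$$

It is nonincreasing in $t$. Given the velocity, $\theta(x)-\theta(y)$ is a centered Gaussian variable whose standard deviation satisfies $\Sigma(x,y)\le CA_{0,1}(x,y)$.

We first collect two-particle estimates; see Refs. [7,8,13] for their zero-diffusivity counterparts. Take particles with cutoffs $\eta'\le\eta$ and diffusivities $\kappa',\kappa$, possibly with different values of $\kappa_0$. Their separation $Z$ is a martingale with self-adjoint generator $\mathcal L=\partial_ib_{ij}\partial_j$, where $|b_{ij}|\le C(|Z|+\eta)^\xi$. On radial functions, $\mathcal L=r^{1-d}\partial_r\,r^{d-1}b(r)\,\partial_r$ with

$$b(r)=\int_\eta^\infty\ell^{\xi-1}(1-e^{-r^2/\ell^2})\,d\ell+\frac{\eta^\xi-\eta'^\xi}{2\xi}+\kappa+\kappa'.$$

Thus $b\asymp(r+\eta)^\xi$ and $|b-b_0|\le C\eta^\xi$, where $b_0=c_0r^\xi$ is the value at zero cutoff.

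The process $V=(\eta^2+|Z|^2)^{z/2}$ has drift at most $C$ and quadratic variation rate at most $CV$. Apply Itô's formula to $V^k$, and to $e^{\phi(s)V}$ with $\phi'=-C\phi^2$. For $s\le t$ and $k\ge1$, this gives

$$\langle V_s^k\rangle^{1/k}\le V_0+C_kt,\qquad \langle e^{cV_s/t}\rangle\le Ce^{2cV_0/t}. \tag{4}$$

Let $f_t(r)$ be the density of $Z_t$ started at zero. For the coefficient $b_0$ it is

$$f_t^0(r)=Ct^{-d/z}\exp[-r^z/(z^2c_0t)].$$

Both radial semigroups preserve nonincreasing functions, so both densities decrease with $r$. Writing $(\cdot,\cdot)$ for the $L^2$ product and a prime for $\partial_r$, we have

$$|\partial B_r|\,b(r)\,|f_t'(r)|=-\partial_t\int_{B_r}f_t, \tag{5}$$

$$\frac d{ds}\big(f_s,f^0_{\lambda(t-s)}\big)=-\int(b-\lambda b_0)\,f_s'\,(f^0_{\lambda(t-s)})'\,dx. \tag{6}$$

For a small fixed $\lambda$ the right side of (6) is nonpositive, so $f_t(0)\le Ct^{-d/z}$.

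For $1/2\le t\le1$, the right side of (5) equals $-(e^{t\mathcal L/2}1_{B_r},\mathcal Lf_{t/2})$. The spectral theorem bounds $\|\mathcal Lf_{t/2}\|_2$ by $C\|f_{t/4}\|_2\le C$. Radial monotonicity gives $\|e^{t\mathcal L/2}1_{B_r}\|_2^2\le|B_r|^2f_t(0)$. Hence $|f_t'|\le Cr/b\le Cr^{z-1}$ for these times, and likewise $|(f_t^0)'|\le Cr/b_0$.

Now integrate (6) with $\lambda=t=1$. On each half of the time interval, bound one factor as just described. Integrate the other in time using (5), whose right side has time integral at most one. Since $1<\xi<2$,

$$|f_1(0)-f_1^0(0)|\le C\int_0^\infty\frac{\eta^\xi\,r\,dr}{b\,b_0}\le C\eta^z.$$

The mean $L^2$ product of the two kernel densities, started at $x$ and $y$, is $f_t(|x-y|)$. The kernels therefore converge in mean square to a limit $K^0$, independent of $\kappa_0$. At time 1, the mean square distance from $K^\eta(x)$ to $K^0(x)$ is at most $C\eta^z$, and that from $K(x)$ to $K(y)$ is at most $C|x-y|^z$.

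To pass to total variation, use Cauchy–Schwarz in a ball of radius $\Lambda$ around a sample particle. By (4), the mean mass outside is at most $Ce^{-c\Lambda^z}$. Choosing $\Lambda$ as a small negative power and rescaling, we find, with $\ell=t^{1/z}$ and $\gamma=z/3$,

$$\langle\|K_{0,t}(x)\|_2^2\rangle\le C\ell^{-d}, \tag{7}$$

$$\langle\|K^\eta_{0,t}(x)-K^0_{0,t}(x)\|\rangle\le C(\eta/\ell)^\gamma, \tag{8}$$

$$\langle A_{0,t}(x,y)\rangle\le C(|x-y|/\ell)^\gamma\qquad(\eta\le\ell). \tag{9}$$

These bounds are uniform in $x$. The composition rule, the independence of disjoint time intervals, the symmetries and (4) thus pass to $\eta=0$. We use the limiting particles only at finitely many times.

We can now define the exponent. Let $g(r)$ be the probability that two limiting kernels are mutually singular:

$$g(r)=P\big(A^0_{0,1}(0,re_1)=1\big),\qquad \zeta=\limsup_{r\to0}\frac{\ln g(r)}{\ln r}.$$

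By scaling and monotonicity in time, $g$ and the moments of $A^0_{0,1}$ are nondecreasing in $r$. By (9), $\zeta\ge\gamma>0$.

To see that $\zeta$ is finite, we show that the flow can pull two clouds apart without any leak. Let $0<\omega<1$, and let $\nu_\pm$ be finite measures on the sets $\{|x|\le1,\ \pm x_1\ge\omega\}$. We claim that for all sufficiently small $t$, with constants depending on $\omega$ but not on $\nu_\pm$,

$$P\big(\nu_\pm K^0_{0,t}\text{ are carried by the balls }\bar B(\pm4e_1,2)\big)\ge\tfrac14e^{-C/t}. \tag{10}$$

Consider the stream function $4x_2\phi(x_1)\chi(x)$ in the plane $(x_1,x_2)$. Here $\phi$ is smooth and equals $\pm1$ for $\pm x_1\ge\omega/2$, and $\chi$ is a smooth cutoff equal to one on $B_{10}$. In unit time its flow translates the two sets by $\pm4e_1$. Truncating its Fourier transform near zero and infinity gives a field $w$ in the Cameron–Martin space of the layers $1/2\le\ell\le1$. We choose the truncation so that the flow of $w$ reproduces these translations within $1/2$.

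Add $w/t$ to the velocity during $[0,t]$. The Girsanov density has second moment $e^{C/t}$, so it suffices to obtain probability $1/2$ under the new law. After rescaling time,

$$dX=w(X)\,ds+\sqrt t\,\big[u^\eta(ds,X)+\sqrt{2\kappa}\,dB\big],\qquad0\le s\le1.$$

Multiply the right side by a smooth cutoff equal to one within unit distance of the unperturbed trajectories. We shall keep the particles within $1/2$ of these trajectories, so the cutoff is harmless.

Choose $z<\alpha<1$, and set $\ell_k=2^{-k}$ and $\tau_k=2^{-\lceil\alpha k\rceil}$. Let $\Phi^0$ be the flow without noise, and let $\Phi^k$ be the flow with $\eta=\ell_k$ and no Brownian term. Taking suprema over $s\in\tau_{k+1}\mathbb Z$, over $s\le s'\le s+\tau_k$ and over space, define

$$L_k=\max\big(1,\sup|\nabla\Phi^k_{s,s'}|\big),\qquad E_k=\sup|\Phi^{k+1}_{s,s'}-\Phi^k_{s,s'}|.$$

For $i\ge1$, the $i$th derivative of the noise driving $\Phi^k$ has size $\sqrt t\,\ell_k^{\xi/2-i}$. The next layer has size $\sqrt t\,\ell_k^{\xi/2}$, and each derivative of it costs $\ell_k^{-1}$. Put

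$$\varepsilon_k=(t\tau_k\ell_k^{-z})^{1/2}\le\sqrt t\,\ell_k^{(\alpha-z)/2}.$$

The Burkholder and Gronwall inequalities give the following bounds in every $L^q$, at each starting point and with the supremum over $s'$ inside:

$$|\nabla\Phi^k-I|+\ell_k|\nabla^2\Phi^k|=O(\tau_k+\varepsilon_k),$$

$$|\Phi^{k+1}-\Phi^k|+\ell_k|\nabla\Phi^{k+1}-\nabla\Phi^k|=O(\ell_k\varepsilon_k).$$

Sobolev's inequality on cubes of side $\ell_k$, summed over cubes and starting times, costs a factor $C\ell_k^{-(d+1)/q}$. Taking $q$ large yields $\langle L_k-1\rangle\le C\ell_k^{c}$ and $\langle E_k\rangle\le C\sqrt t\,\ell_k$.

Now take $\eta=\ell_n$, and let $D_k$ be the largest distance between the full particle flow and $\Phi^k$ over the grid intervals of length $\tau_k$. The Brownian term has the size of one more layer, so $\langle D_n\rangle\le C\ell_n$. Replace the full flow by $\Phi^k$ on one subinterval of length $\tau_{k+1}$ at a time. Each replacement costs at most $L_k(D_{k+1}+E_k)$, so

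$$\frac{D_k}{\tau_k}\le L_k\frac{D_{k+1}+E_k}{\tau_{k+1}},\qquad D_0\le\Big(\prod_{k\ge0}L_k\Big)\Big(\sum_{k\ge0}\frac{E_k}{\tau_{k+1}}+\frac{D_n}{\tau_n}\Big).$$

The product is bounded in probability, uniformly in $t\le1$. Since $\alpha<1$, the series has mean $O(\sqrt t)$ and $D_n/\tau_n\to0$ in mean. For small $t$, the product times the series is at most $1/4$ with probability at least $1/2$. This event involves only the velocity. On it, the mass that strays farther than $1/2$ from the unperturbed trajectories tends to zero in probability as $n\to\infty$. This proves (10).

Call two measures *$R$-split* if they are carried by two balls of radius $R$ whose centers are $4R$ apart. Apply (10) at scale $3R$ with $\omega=1/3$. For a small fixed $t_*$ we obtain:

$$\text{an $R$-split pair becomes $6R$-split in time } t(3R)^z \text{ with probability at least } c,\ \text{ for } t_*/7\le t\le t_*. \tag{11}$$

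Iterating (11) from two point masses gives $g(r)\ge cr^C$. Hence $\zeta<\infty$.

We turn to the inertial range statistics, beginning with upper bounds. Let $0<\beta<\zeta$ and $\epsilon>0$. We claim that for all large $p$, all $0\le\eta\le r\le1$, and all pairs with $|x-y|,|x'-y'|\le r$,

$$\langle A_{0,1}(x,y)^p\rangle\le Cr^\beta, \tag{12}$$

$$\langle A_{0,1}(x,y)^pA_{0,1}(x',y')^p\rangle\le Cr^{2\beta-\epsilon}\Delta^{-\beta}. \tag{13}$$

In (13) we assume $\eta>0$ and $r\le\Delta=|x-x'|\le\sqrt d$. It suffices to treat small $r$.

The argument starts from Dobrushin's contraction inequality [14]. Write $K_{0,s}(x)-K_{0,s}(y)=A_{0,s}(\nu_1-\nu_2)$, where $\nu_1,\nu_2$ are probability measures with $A_{0,s}\nu_1\le K_{0,s}(x)$ and $A_{0,s}\nu_2\le K_{0,s}(y)$. Then $A_{0,t}\le A_{0,s}\iint A_{s,t}\,d\nu_1d\nu_2$. Jensen's inequality and induction give, for times $0=t_0<\dots<t_n\le1$,

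$$A_{0,1}(x,y)^{q+2}\le\mathsf E\prod_{j=1}^nA_j^q,\qquad A_j=A_{t_{j-1},t_j}(X_{t_{j-1}},Y_{t_{j-1}}), \tag{14}$$

where $X,Y$ are particles released from $x,y$.

Choose $\beta_1>\beta$ and $0<\epsilon_1,\vartheta<1$ with $\beta_1<(1-\epsilon_1)\zeta$ and $\vartheta\beta_1>\beta$. By the definition of $\zeta$, there are arbitrarily large $M$ such that $g(2^{1/z}M^{\epsilon_1-1})<M^{-\beta_1}/2$. The moments of $A^0$ decrease to $g$ as their order grows. Using (8), we can therefore choose $q$, and then $\eta_0>0$, such that

$$\langle A_{0,1/2}(x,y)^q\rangle\le\tfrac23M^{-\beta_1}\quad\text{if }\eta\le\eta_0,\ |x-y|\le M^{\epsilon_1-1}. \tag{15}$$

If $\eta_0$ is small enough, two such pairs also satisfy

$$\langle A_{0,1/2}(x,y)^qA_{0,1/2}(x',y')^q\rangle\le M^{-2\beta_1}\quad\text{if }|x-x'|\ge\Lambda, \tag{16}$$

with $\Lambda$ independent of $\eta\le\eta_0$. Indeed, (8) allows us to replace $\eta$ by $\eta_0$, and (9) reduces the pairs to finitely many shapes. For each shape, mollifying empirical measures approximates $A$ in $L^1$ by a bounded continuous function of the relative positions of finitely many particles. The error does not depend on the location of the pair. The covariations between the relative positions in the two groups are second differences of $b_{ij}$, and they vanish at large distance because $\nabla^2b_{ij}(Z)=O(|Z|^{\xi-2})$. The limiting martingale problem has smooth nondegenerate coefficients of subquadratic growth and is well posed. The two groups therefore become independent as $|x-x'|\to\infty$ [15], and (16) follows from (15).

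Set $\ell_j=M^jr/\eta_0$ and $t_j=\ell_j^z$ for $j\ge1$, with $M^z\ge4$, and let $n$ be the last index with $\ell_n\le1$. Write $\rho_j=|X_{t_j}-Y_{t_j}|/\ell_j$ and $k=\beta_1/\epsilon_1$. Conditionally on the past, the mean of $A_j^q$ is at most $M^{-\beta_1}(1+\rho_{j-1})^k$. This follows from (15) when $\rho_{j-1}\le M^{\epsilon_1}$, and from $A_j\le1$ otherwise.

The weights are controlled by (4). For $v_j=V_{t_j}/\ell_j^z$, the conditional mean of $e^{cv_j}$ is at most $Ce^{cv_{j-1}/2}$. Backward induction gives $\langle\exp(\frac c2\sum_{j\le n}v_j)\rangle\le C^{n}$. As $\rho_j^z\le v_j$, every fixed power of $\prod_{j<n}(1+\rho_j)$ has mean at most $C^n$, with $C$ independent of $M$. Hölder's inequality now yields

$$\Big\langle\prod_jA_j^q\Big\rangle\le\Big\langle\prod_j\frac{A_j^q}{(1+\rho_{j-1})^k}\Big\rangle^{\vartheta}\Big\langle\prod_j(1+\rho_{j-1})^{k\vartheta/(1-\vartheta)}\Big\rangle^{1-\vartheta}\le C^nM^{-\vartheta\beta_1n}.$$

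For large $M$ this is at most $M^{-\beta n}\le Cr^\beta$, which proves (12).

For (13), apply (14) to both pairs, but keep the factors of the second pair only in the $n'$ blocks with $\ell_j\le\Delta r^{\epsilon/\beta}$. By the exponential martingale inequality, $|X-X'|$ stays above $\Delta/2$ during these blocks, except with probability $C\exp(-cr^{-z\epsilon/\beta})$. Insert the indicator of this separation at the start of each of these blocks. Then (16) bounds its conditional mean by $M^{-2\beta_1}(1+\rho_{j-1})^{2k}(1+\rho'_{j-1})^{2k}$. The same Hölder argument gives $M^{-\beta(n+n')}$. Since $M^{-n'}\le Cr^{1-\epsilon/\beta}/\Delta$, this proves (13).

At $\eta=0$, inequality (12) gives $g(r)\le Cr^\beta$ for every $\beta<\zeta$. The limsup defining $\zeta$ is therefore a limit.

The lower bound requires more, because singularity of the limiting kernels must survive viscosity and diffusion, and must be visible to a smooth initial field. We prove that there are $c,\eta_1>0$ such that

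$$P\big(\Sigma(x,y)\ge c\big)\ge r^{\zeta+o(1)}\quad\text{for }|x-y|=r,\ \eta\le\eta_1r. \tag{17}$$

Rescale so that $|x-y|=1$, the final time being $T_*=r^{-z}$. Let

$$\Omega_j=\{A^0_{0,2^j}(x,y)=1\},\qquad G_j=P(\Omega_j)=2^{-\sigma j+o(j)},\qquad\sigma=\zeta/z.$$

Choose $N$ so that $2^N$ is comparable to a small fixed multiple of $T_*$. Put $\sigma'=\sigma+1/12$, and let $n$ maximize $2^{\sigma'j}G_j$ over $0\le j\le N$. Selecting a record scale in this way is a classical device; compare Ref. [16]. We have $n=N-o(N)$ and

$$G_j\le2^{\sigma'(n-j)}G_n\qquad(0\le j\le n). \tag{18}$$

Set $T=2^{n-1}$, $\nu_1=K^0_{0,T}(x)$ and $\nu_2=K^0_{0,T}(y)$. Fix $k>1+\sigma'$. Measuring the distances below in units of $T^{1/z}$, consider three conditions:

1. $\iint|x'-y'|^{kz}\,d\nu_1d\nu_2\le C_1$.
2. $W\ge c_1$, where $W$ is the infimum of $\int\min(1,|x'-y'|)^\gamma\,d\pi$ over couplings $\pi$ of $\nu_1,\nu_2$.
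3. $\|K^\eta_{0,T}(x)-\nu_1\|+\|K^\eta_{0,T}(y)-\nu_2\|\le\epsilon$.

We show that each fails on a subset of $\Omega_n$ of probability at most $G_n/4$. The constants $C_1,c_1$ will not depend on $n$ or $\epsilon$, and condition 3 will require only $\eta\le\eta_1(\epsilon)$.

For condition 1, let $m_j=\langle1_{\Omega_j}|Z_{2^j}|^{kz}\rangle$ for the limiting particles. By (4), $m_{j+1}\le2m_j+C2^{jk}G_j$. Together with (18) and $G_0>0$, this gives

$$m_{n-1}\le C\sum_{j<n}2^{n-j}2^{jk}G_j\le CT^kG_n.$$

Markov's inequality then fixes $C_1$.

For condition 2, inequality (9) shows that the conditional probability of $\Omega_n$ given the past at time $T$ is at most $CW1_{\Omega_{n-1}}$. Hence $P(\Omega_n,\,W<c_1)\le Cc_1G_{n-1}\le Cc_1G_n$, which fixes $c_1$.

For condition 3, put $s_0=0$ and $s_j=2^{j-1}$ for $j\ge1$. Replacing one kernel at a time bounds the error by $\sum_{j<n}e_j$, where

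$$e_j=\int\|K^\eta_{s_j,s_{j+1}}(x')-K^0_{s_j,s_{j+1}}(x')\|\,\big[K^0_{0,s_j}(x)+K^0_{0,s_j}(y)\big](dx').$$

It suffices to exclude the events $F_j=\{e_j>\epsilon2^{-j/6}/10\}$. By (8), the conditional mean of $e_j$ at time $s_j$ is at most $C\eta^\gamma2^{-j/3}$. Thus the event $F_j'=F_j\cap\{A^0_{0,s_j}=1\}$ has probability at most $C(\eta^\gamma/\epsilon)2^{-(\sigma+1/6)j+o(j)}$.

On $\Omega_n$, almost every pair of particles present at time $s_{j+1}$ must have mutually singular kernels at time $2T$. At least a time $T$ remains. For a pair at distance $\rho$, monotonicity and (18) bound the probability of this by

$$g(\rho/T^{1/z})\le C(1+\rho^z)^{\sigma'}G_n.$$

Hölder's inequality and (4) give, for any $\vartheta<1$,

$$P(\Omega_n\cap F_j)\le CG_n\big\langle1_{F_j'}(1+|Z_{s_{j+1}}|^z)^{\sigma'}\big\rangle\le CG_n\,(\eta^\gamma/\epsilon)^\vartheta\,2^{[\sigma'-\vartheta(\sigma+1/6)]j+o(j)}.$$

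For $\vartheta$ near one the series converges. Its sum is below $G_n/4$ once $\eta\le\eta_1(\epsilon)$. The three conditions, which involve the velocity only up to time $T$, therefore hold together with probability at least $G_n/4$.

After a common translation, conditions 1 and 2 place $(\nu_1,\nu_2)$ in a fixed weakly compact set of pairs of distinct measures. By the Cramér–Wold theorem, the two measures of any such pair disagree on some half-space whose boundary is null for both. Remove a thin slab along this boundary and the exterior of a large ball. This leaves two compact sets $U_\pm$, with null boundaries, on opposite sides of the slab, and a number $h>0$, such that

$$|(\nu_1-\nu_2)(U_+)|>h,\qquad(\nu_1+\nu_2)\big((U_+\cup U_-)^c\big)<h/10.$$

These inequalities persist in a weak neighborhood of the pair, so finitely many choices cover the compact set. We now fix $\epsilon$ below $h/10$ for all of them.

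Apply (10) to the restrictions of $\nu_1+\nu_2$ to $U_\pm$, and then iterate (11). The durations can be adjusted to end exactly at $T_*$, because consecutive partial sums of $\sum_i6^{iz}$ have ratio at most 7. There are $O(1+N-n)=o(N)$ steps. With conditional probability at least $2^{-o(N)}$, the two parts are therefore $R$-split at time $T_*$, with $R\asymp T_*^{1/z}$. By (8), replacing $K^0$ by $K^\eta$ during $[T,T_*]$ changes the signed measure by more than $h/10$ with conditional probability at most $C2^{-N/3}$. This is negligible in comparison.

Return to the original units, in which $R\asymp1$. Take a smooth compactly supported function with values in $[0,1]$, equal to one on the first ball and zero on the second. Approximate it uniformly within $h/10$ by a band-limited function $\varphi\in L^2$. For $\mu=K^\eta_{0,1}(x)-K^\eta_{0,1}(y)$, the estimates above give $|\int\varphi\,d\mu|\ge h/2$. The spectrum of $\theta_0$ is bounded below on the Fourier support of $\varphi$, so Cauchy–Schwarz gives $\Sigma\ge c$. The total probability is at least $G_n2^{-o(N)}=r^{\zeta+o(1)}$, which proves (17).

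Part (a) follows. Conditional Gaussianity and (12) give the upper bounds. Together with (17), it gives the lower bound in (2) for every threshold when $\eta\le\eta_1r$. To reach all $\eta\le r$, apply this bound at separation $Jr$ with threshold $Ja$, where $J=\lceil1/\eta_1\rceil$. One of the $J$ increments of length $r$ must exceed $a$, and they all have the same law. Finally, $S_p(r)\ge P(|\delta_r\theta|>1)$.

We next examine the width of the cliffs. Equation (2) at $r=\eta$ shows that jumps of Kolmogorov width occur with the saturation exponent. It also gives the lower bound in (b), since $S_p(\eta)\le\langle|\eta\nabla\theta|^p\rangle$.

For the upper bound, let $t=\eta^z$. The Bismut–Elworthy–Li formula [17], applied to the Brownian motion at fixed velocity, reads

$$\nabla\,\mathsf Ef(X_t)=\mathsf E[f(X_t)H],\qquad H=\frac1{t\sqrt{2\kappa}}\int_0^t(\nabla_xX_s)^{\mathsf T}dB_s.$$

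The velocity gradient has variance $C\eta^{-z}$ per unit time, and $\kappa t\asymp\eta^2$. All moments of $\eta H$ are therefore bounded. As $\mathsf EH=0$, a second particle $Y$ released from $x$ gives

$$\|\nabla_xK_{0,1}(x)\|\le C\,\mathsf E\big[\,|H|\,A_{t,1}(X_t,Y_t)\big].$$

By Jensen's inequality, (12) and (4), for large $p$,

$$\langle|\nabla\theta|^p\rangle\le C\big\langle|H|^p(\eta+|X_t-Y_t|)^\beta\big\rangle\le C\eta^{\beta-p}.$$

For $p>d$, Morrey's inequality bounds increments in the unit cube by $C|x-y|^{1-d/p}\|\nabla\theta\|_{L^p}$. A change larger than $a$ over a distance $\eta^{1+\epsilon}$ thus has probability at most $C\eta^{\epsilon p-(1+\epsilon)d}$. Since $p$ is arbitrary, (b) is proved.

It remains to determine how the cliffs are arranged. Let $\mathcal N$ be their number in $Q$. By (2),

$$\langle\mathcal N\rangle=(r/\eta)^m\eta^{\zeta+o(1)}.$$

By (13) and conditional Gaussianity, two sites at distance $\Delta$ are both cliffs with probability at most $\eta^{\zeta-o(1)}(\eta/\Delta)^\zeta$. Summing over pairs,

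$$\langle\mathcal N^2\rangle\le\eta^{-o(1)}\langle\mathcal N\rangle\max\{1,(r/\eta)^{m-\zeta}\}.$$

The inequality $P(\mathcal N>0)\ge\langle\mathcal N\rangle^2/\langle\mathcal N^2\rangle$ gives the lower bound in (3). The inequality $P(\mathcal N>0)\le\langle\mathcal N\rangle$ gives one of the two upper bounds.

For the other, we prove the stronger estimate

$$P\big(|\theta(x)-\theta(y)|>a\text{ for some sites }x,y\text{ within }\eta\text{ of }Q\big)\le\eta^{-o(1)}r^\zeta. \tag{19}$$

Put $t=r^z/2$ and $\Lambda=\eta^{-\epsilon}$, and call a probability negligible if it is smaller than every power of $\eta$. There are at most $C\eta^{-d}$ sites, so negligible events can be excluded at all of them at once.

Cut $[0,t]$ into $J=\lceil\ln^2\eta\rceil$ equal intervals. Whatever the past, (7) shows that each interval ends with $\|K\|_2^2\le C(J/t)^{d/z}$ with probability at least $1/2$. The $L^2$ norm cannot increase with time, because the flow preserves volume. Hence $\|K_{0,t}(x)\|_2^2\le\Lambda r^{-d}$, except with the negligible probability $2^{-J}$.

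Let $\mathcal B$ be the ball of radius $\Lambda r$ around the position at time $t$ of a particle released from a corner of $Q$. By (4), each kernel has mass at most $\eta$ outside $\mathcal B$, except with negligible probability. Cauchy–Schwarz then gives, for all the pairs of sites simultaneously,

$$A_{0,1}(x,y)\le2\eta+C\Lambda^{d+1}\bar A,\qquad\bar A^p=|\mathcal B|^{-2}\iint_{\mathcal B\times\mathcal B}A_{t,1}^p.$$

The ball is independent of the velocity after time $t$, so (12) gives $\langle\bar A^p\rangle\le C(\Lambda r)^\beta$. Up to a negligible term, some pair has $A_{0,1}>\eta^\epsilon$ with probability at most $C\Lambda^{p(d+2)+\beta}r^\beta$. If no pair does, the Gaussian tail makes a difference larger than $a$ negligible. Letting $\epsilon\to0$ at fixed $p$, and then $\beta\to\zeta$, proves (19) and completes the proof of the theorem. ∎

In summary, saturation, the Kolmogorov width of the cliffs and their clustering are governed by one quantity: the probability that two Lagrangian clouds remain mutually singular. If $\zeta_\infty\le d$, equations (3) and (19) show that a cube in which the scalar varies by more than $a$ contains a jump of Kolmogorov width with conditional probability $\eta^{o(1)}$. An occupied $m$-dimensional cube holds on average $\eta^{o(1)}\max\{1,(r/\eta)^{m-\zeta_\infty}\}$ cliff sites. A single probe, for which $m=1$, therefore sees power-law clusters of these strongest cliffs only if $\zeta_\infty<1$.

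The result has definite limits. It concerns a velocity that is white in time, and a fixed jump amplitude rather than the threshold on the rms gradient used in Ref. [1]. The $o(1)$ terms leave open the prefactor of the width and the constant ratio of the distribution tails reported there. We have not computed $\zeta_\infty$, nor decided for which $\xi$ it is below $d$. Formula (3) holds in either case, and the measured values [1,5] lie in the range where it gives $D_F=d-\zeta_\infty$.

---

[1] F. Moisy, H. Willaime, J. S. Andersen and P. Tabeling, Phys. Rev. Lett. **86**, 4827 (2001).

[2] R. H. Kraichnan, Phys. Fluids **11**, 945 (1968); Phys. Rev. Lett. **72**, 1016 (1994).

[3] V. Yakhot, Phys. Rev. E **55**, 329 (1997); M. Chertkov, Phys. Rev. E **55**, 2722 (1997); E. Balkovsky and V. Lebedev, Phys. Rev. E **58**, 5776 (1998).

[4] A. Celani, A. Lanotte, A. Mazzino and M. Vergassola, Phys. Rev. Lett. **84**, 2385 (2000); Phys. Fluids **13**, 1768 (2001).

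[5] K. P. Iyer, J. Schumacher, K. R. Sreenivasan and P. K. Yeung, Phys. Rev. Lett. **121**, 264501 (2018).

[6] D. Buaria, arXiv:2606.14696.

[7] Y. Le Jan and O. Raimond, Ann. Probab. **30**, 826 (2002).

[8] T. D. Drivas, L. Galeati and U. Pappalettera, arXiv:2509.10211.

[9] M. Bagnara and U. Pappalettera, arXiv:2612.46979.

[10] S. Armstrong and S. Zahedi, arXiv:2612.50939.

[11] G. F. Lawler, Electron. J. Probab. **1**, paper 2 (1996).

[12] H. Kunita, *Stochastic Flows and Stochastic Differential Equations* (Cambridge University Press, 1990).

[13] D. Bernard, K. Gawędzki and A. Kupiainen, J. Stat. Phys. **90**, 519 (1998).

[14] R. L. Dobrushin, Theory Probab. Appl. **1**, 65 (1956).

[15] D. W. Stroock and S. R. S. Varadhan, *Multidimensional Diffusion Processes* (Springer, 1979), Chaps. 10 and 11.

[16] H. Furstenberg, Math. Systems Theory **1**, 1 (1967).

[17] K. D. Elworthy and X.-M. Li, J. Funct. Anal. **125**, 252 (1994).
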